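\documentclass[12pt,oneside]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[hidelinks]{hyperref}
\newtheorem{thm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\EE}{\mathbb E}\newcommand{\FF}{\mathbb F}\newcommand{\GG}{\mathbb G}
\newcommand{\NN}{\mathbb N}\newcommand{\ZZ}{\mathbb Z}\newcommand{\SP}{\mathbb S}
\newcommand{\cA}{\mathcal A}\newcommand{\cC}{\mathcal C}\newcommand{\fm}{\mathfrak m}
\newcommand{\bj}{\mathbf j}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\BAR}{Bar}
\DeclareMathOperator{\Tor}{Tor}\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Spec}{Spec}
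\DeclareMathOperator{\Nm}{Nm}\DeclareMathOperator{\Conf}{Conf}

\title{The sharp May nilpotence theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We show that, at every prime $p$ and every height $h\geq1$, there is a nonzero $K(h)$-local $\EE_n$-ring with $p^k=0$ if and only if $n<2k$. It follows that mod $p$ homology detects the nilpotence of classes killed by $p^k$ in $\EE_n$-rings exactly when $n\geq2k$. The main step is to study the iterated bar constructions of the map from a free $\EE_\infty$-algebra to a strict polynomial algebra over Morava $E$-theory.
\end{abstract}
\tableofcontents

\section{Introduction}

How much of a ring spectrum is visible to ordinary homology depends on how commutative the ring is. The Morava $K$-theory $K(h)$, for $0<h<\infty$, is a nonzero associative ring with no homology at all. For $\EE_\infty$-rings, in contrast, May conjectured that integral homology detects nilpotence. Mathew, Naumann and Noel proved this, and a central case of their result is the following.

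\begin{thm}[\cite{MNN}]
An $\EE_\infty$-ring in which a power of $p$ vanishes is $K(h)$-acyclic for all $0\leq h<\infty$.
\end{thm}

Prompted by their questions, Hahn \cite{Hahn} studied how much commutativity this requires. Say that a ring spectrum $R$ satisfies the \emph{$k$th May nilpotence criterion} if every $x\in\pi_*R$ with $p^kx=0$ and with nilpotent image in $H_*(R;\FF_p)$ is nilpotent. All $\EE_2$-rings satisfy the first criterion, by the Hopkins--Mahowald theorem that the free $\EE_2$-ring with $p=0$ is $\FF_p$ (see \cite{MNN}).

For odd $p$, Hahn used the Cohen--Moore--Neisendorfer theorem to construct nonzero $K(h)$-local $\EE_{2k-1}$-rings with $p^k=0$. He proved that this is sharp at height $1$ and obtained partial results at height $2$, leaving sharpness at higher heights open. To our knowledge it was not known, for any $k\geq2$, whether there is a finite $n$ such that all $\EE_n$-rings satisfy the $k$th criterion.

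We settle both problems, at every prime.

\begin{theorem}\label{thm:main}
Let $p$ be a prime and let $h,k,n\geq1$ be integers. There is a nonzero $K(h)$-local $\EE_n$-ring in which $p^k=0$ if and only if $n<2k$.
\end{theorem}

\begin{corollary}\label{cor:may}
All $\EE_n$-rings satisfy the $k$th May nilpotence criterion if and only if $n\geq2k$.
\end{corollary}

\begin{remark}
Burklund \cite{Bur} constructs generalized Moore spectra of every type that are $\EE_n$-rings. Theorem~\ref{thm:main} shows that $\SP/(p^k,v_1^{i_1},\dots,v_{h-1}^{i_{h-1}})$, with its bottom cell as unit, is never an $\EE_{2k}$-ring, however large the exponents $i_j$ are.
\end{remark}

In fact we determine all the elements of Morava $E$-theory that can be killed in an $\EE_n$-algebra. Let $E$ be the height $h$ theory over $\kappa=\overline\FF_p$, let $O=\pi_0E$ have maximal ideal $\fm$, and let $K=E/\fm$. Write $P_m\colon O\to E^0(B\Sigma_m)$ for the total power operation. Let $A_1$ be the quotient of $E^0(B\Sigma_p)$ by the transfer ideal, and let $c\in A_1$ be the Euler class of the reduced complex permutation representation. The operation $P_p$ induces a finite flat ring map $t\colon O\to A_1$. Using its trace, we define ideals
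\[J_k=\Tr_t(c^{k+1}A_1)\subset O .\]

\begin{theorem}\label{thm:Ealg}
Let $n\geq2$ and $a\in O$. There is a nonzero $K(h)$-local $\EE_n$-$E$-algebra in which $a=0$ if and only if $a\in J_{\lfloor n/2\rfloor}$.
\end{theorem}

The obstruction to killing $a$ lives on the spaces $B_m(\mathbb R^n)=\Conf_m(\mathbb R^n)/\Sigma_m$ of unordered configurations.

\begin{definition}
An element $a\in O$ is \emph{$n$-negligible} if $P_m(a)$ maps to zero in $K^0(B_m(\mathbb R^n))$ for every $m\geq1$.
\end{definition}

An element that vanishes in a nonzero $K(h)$-local $\EE_n$-$E$-algebra is $(n+1)$-negligible. Most of our work therefore goes into the next result.

\begin{theorem}\label{thm:negligible}
For $k\geq1$, the set of $(2k+1)$-negligible elements is $J_k$. Moreover, $J_k\cap\ZZ_p=p^{k+1}\ZZ_p$ for all $k\geq0$.
\end{theorem}

Our argument has a parallel in Levy's proof of the spectral Sullivan conjecture \cite{Levy}. He considers the map $\SP\{x\}\to\Sigma^\infty_+\NN$ from a free $\EE_\infty$-ring to a strict polynomial ring. Its failure to be an equivalence is built from $BC_p$, as one can see from the layers of the symmetric power filtration, and he exploits this by taking two bar constructions. We take $2k+2$ bar constructions of the same map, over $E$ and with the augmentation $x\mapsto0$. By periodicity, the result is the restriction map from $B\Sigma_m$ to $B_m(\mathbb R^{2k+1})$. The layers do not all vanish $K(h)$-locally, but only $h$ of them remain beyond the bottom one. They assemble into complexes of free modules of length $h$ over the $h$-dimensional ring $O$. We prove that these complexes are exact away from $\fm$, and a depth argument then rules out all higher differentials.

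We rely on the work of Strickland and Rezk on power operations, and on the cofreeness of $O$, due to Rezk and to Burklund--Schlank--Yuan. The passage from a simplicial resolution to a Koszul complex follows Behrens--Rezk \cite{BR}. The complexes of Section~\ref{sec:isog} are relatives of Rezk's modular isogeny complexes \cite{RezkMIC}.

The Hopkins--Mahowald theorem says more than the case $k=1$ of Theorem~\ref{thm:main}. This suggests a question that we do not answer.

\begin{question}
Does every $\EE_{2k}$-ring with $p^k=0$ lie in the thick tensor ideal generated by $\FF_p$?
\end{question}

\section{Bar constructions}\label{sec:bar}

In this section we reduce the description of negligible elements to the vanishing of some $\Tor$ groups.

A \emph{weighted module} is a sequence $Y=(Y(m))_{m\geq0}$ of perfect $E$-modules. It is \emph{free} if each $Y(m)$ is a finite sum of shifts of $E$. We use the graded tensor product, and we form homotopy orbits $K(h)$-locally. Norm maps for finite groups are then equivalences \cite{HSad}.

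Let $\cA$ be the $\infty$-category of $\EE_\infty$-algebras $B$ in weighted modules with $B(0)=E$. It is pointed and has finite colimits. The cofiber of $B'\to B$ is $B\otimes_{B'}E$, and the suspension of $B$ is $\BAR B=E\otimes_BE$. For $Y$ in positive weights, the free algebra $\Sym Y$ lies in $\cA$, and $\BAR\Sym Y=\Sym\Sigma Y$.

Let $Q^i(B)$ be the degree $-i$ part of the indecomposables of the $E_*$-algebra $\pi_*B$. Put $\Delta^i=Q^i(\Sym\Sigma^{-i}E)$, with generator $x$ in weight $1$. Substitution makes $\Delta^i$ a ring that acts naturally on $Q^i$. Let $\GG$ be the $p$-divisible group of $E$ over $O$. We recall the following results; see also \cite{BR}.

\begin{theorem}[\cite{Str,RezkCong,RezkKoszul}]\label{thm:recall}\leavevmode
\begin{enumerate}
\item If $Y$ is free, so is $\Sym Y$. On one generator of even (resp.\ odd) degree and weight $1$, its homotopy is polynomial on even classes (resp.\ exterior on odd classes) in weights $p^j$. Thus $\Delta^i=\bigoplus_{j\geq0}\Delta^i_j$ with $\Delta^i_0=O$, and $Q^i(\Sym Y)=\Delta^i\otimes_O\pi_{-i}Y$.
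\item The quotient $A_j$ of $E^0(B\Sigma_{p^j})$ by the transfer ideal is a local ring, finite free over $O$ via the unit map $s$. It carries the universal isogeny $s^*\GG\to t^*\GG$ of degree $p^j$, where $t$ is induced by $P_{p^j}$. The Euler class $c_j\in A_j$ of the reduced complex permutation representation is the derivative of this isogeny, up to a unit.
\item Suspension identifies $\Delta^1_j$ with $\Hom_s(A_j,O)\subset\pi_0\Sym^{p^j}E$. The product is dual to composition of isogenies, and $O$ acts on the right through $t$. The suspension maps $\Delta^{i+1}\to\Delta^i$ are ring maps, and they identify both $\Delta^{2k+1}_j$ and $\Delta^{2k+2}_j$ with $c_j^k\Delta^1_j$.
\item The ring $\Delta^1$ is Koszul: $C_j=\Tor_j^{\Delta^1}(O,O)$ is concentrated in grade $j$ and is a finite free left $O$-module. Moreover $C_j=0$ for $j>h$.
\end{enumerate}
\end{theorem}

In grade $j$, the bar complex computing $\Tor^{\Delta^1}(O,O)$ is a complex of $A_j$-modules. Multiplication by $c_j^k$ identifies it with the corresponding complex for $\Delta^{2k+1}$. So $\Delta^{2k+1}$ is also Koszul, and $O$ has a Koszul resolution with terms $\Delta^{2k+1}\otimes_Oc_j^kC_j$ for $0\leq j\leq h$.

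Choose a homotopy associative product on the $E$-module $K$ \cite{StrProd}. We regard $K_*Y=\pi_*(K\otimes_EY)$ as a $\ZZ/2$-graded $\kappa$-vector space. The functor $K_*$ is monoidal. It need not respect the symmetry when $p=2$, but it does so when one of the two factors is free, which is all we use. For $i\geq1$, the cogroup structure on $\BAR^iB$ makes $K_*\BAR^iB$ a coalgebra, connected and of finite type for the weight grading.

\begin{definition}
For $i\geq1$, let $G_i(B)$ be the pointed set of grouplike elements of $\prod_mK_0(\BAR^iB)(m)$. Equivalently, it is the set of characters of the weightwise dual algebra that vanish on odd classes.
\end{definition}

If $B=\Sym Y$ with $Y$ free, then $K_*\BAR^iB$ is a bicommutative Hopf algebra, so $G_i(B)$ is an abelian group. Algebra maps between such $B$ induce group homomorphisms.

\begin{lemma}\label{lem:free}
Let $Y$ be free of finite total rank. Then $y\mapsto\exp(y)=\sum_m\Nm^{-1}(y^{\otimes m})$ defines an isomorphism $\pi_0\Sigma^iY\to G_i(\Sym Y)$.
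\end{lemma}

\begin{proof}
Put $Z=\Sigma^iY$. The weightwise dual $(\Sym Z)^\vee$ is an $\EE_\infty$-algebra. The natural algebra map $\Sym(Z^\vee)\to(\Sym Z)^\vee$ is given by norms, so it is an equivalence. Under it, $\exp(y)$ is the reduction of the $\EE_\infty$-map $\chi_y\colon\bigoplus_m\Sym^m(Z^\vee)\to E$ that extends $y$.

Both sides of the claim take sums to products, so we may assume that $Z$ has rank one. If $Z$ is odd, both sides are trivial. If $Z=E$, we must show that $y\mapsto\chi_y\bmod\fm$ is a bijection from $O$ to the set of $O$-algebra maps $\bigoplus_m\pi_0\Sym^mE\to\kappa$. This is the cofreeness theorem \cite[Section 3]{BSY}, which says that $O$ is the cofree algebra with power operations on the $O$-algebra $\kappa$.
\end{proof}

Let $B=\Sym Y$ be as in the lemma. A class $z\in\pi_{-i}B(m)$ with $m\geq1$ defines a map $\Sym\Sigma^{-i}E\to B$, with generator in weight $m$. Let $[z]\in G_i(B)$ be the image of $\exp(1)$. Then $z\mapsto[z]$ is additive and kills products. Indeed, it suffices to check this in a free algebra on two generators, where by Lemma~\ref{lem:free} we may set each generator to zero in turn.

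Define $v\colon\Delta^i\to O$ by
\[[\gamma x]=[v(\gamma)x].\]
It is the identity on $O$, and naturality gives
\begin{equation}\label{eq:v}v(\gamma\gamma')=v(v(\gamma)\gamma').\end{equation}
So $a\cdot\gamma=v(a\gamma)$ makes $O$ a right $\Delta^i$-module, which we call $N$. Since $G_{i+1}(B)=G_i(\BAR B)$, the maps $v$ are compatible with suspension. By Lemma~\ref{lem:free}, the formula $a\otimes z\mapsto[az]$ defines an isomorphism
\begin{equation}\label{eq:N}N\otimes_{\Delta^i}Q^i(B)\cong G_i(B),\end{equation}
natural for all algebra maps between such $B$.

\begin{lemma}\label{lem:exact}
Let $\Sym Y\to B\to B'$ be a cofiber sequence in $\cA$, with $Y$ free of finite total rank. Then $G_i(\Sym Y)\to G_i(B)\to G_i(B')$ is an exact sequence of pointed sets.
\end{lemma}

\begin{proof}
We begin with some algebra. Let $P$ be a connected bicommutative Hopf algebra that is polynomial on even classes. Let $H$ be a connected algebra with a central map $P\to H$ and a coproduct making it a $P$-module coalgebra. Let $\bar P\subset H$ be the image of $P$, let $L$ be the Hopf kernel of $P\to\bar P$, and put $C=H\otimes_P\kappa$.

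By \cite[Theorem 4.4]{MM}, $P$ is free over $L$, and $H\cong\bar P\otimes C$ as a $\bar P$-module and $C$-comodule. Hence $\Tor^P(H,\kappa)\cong C\otimes\Tor^L(\kappa,\kappa)$. Since $L$ is reduced, it is polynomial by Borel's structure theorem. So the algebra $\Tor^P(H,\kappa)$ is generated by $C$ and by classes of filtration $1$ and odd total degree. In particular, a multiplicative homological spectral sequence with this $E^2$-page collapses.

Write $\Sym Z\to X\to X'$ for the $i$-fold bar construction of the given sequence. The cofiber can be formed in two steps, first on the even part of $Z$ and then on the odd part. So it suffices to treat these cases separately.

Suppose $Z$ is even. Take $P=K_*\Sym Z$ and $H=K_*X$. The bar spectral sequence $\Tor^P(H,\kappa)\Rightarrow K_*X'$ collapses, so $C\to K_*X'$ is injective. A grouplike element $g$ that becomes trivial in $X'$ is therefore $C$-coinvariant, and so has all its components in $\bar P$. To lift $g$ to $P$, we extend a character along the inclusion $\bar P^\vee\subset P^\vee$. Adjoining the elements of $P^\vee$ one weight at a time gives a chain of Hopf subalgebras, each free and finitely generated as an algebra over the previous one. The character extends at each step by the Nullstellensatz.

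Suppose $Z$ is odd. The fiber of $X\to X'$ has positive weight. So $X$ is the totalization of the Amitsur complex $X'\otimes(\Sym\Sigma Z)^{\otimes\bullet}$, and this totalization is finite in each weight. The Amitsur complex is a cosimplicial cogroup. The dual of its spectral sequence is thus multiplicative, and has the form
\[\Tor^P(H,\kappa)\Rightarrow(K_*X)^\vee,\qquad P=(K_*\Sym\Sigma Z)^\vee,\quad H=(K_*X')^\vee .\]
Here $P$ is polynomial on even classes, by the norm equivalence in the proof of Lemma~\ref{lem:free}. It follows that $(K_*X)^\vee$ is generated by the image of $H$ together with odd classes. Hence $G_i(B)\to G_i(B')$ is injective.
\end{proof}

Now consider the map $\Sym E\to E[\NN]$, with generator in weight $1$. Its bar construction is the map $\Sym\Sigma E\to E\oplus\Sigma E$ to the trivial square zero extension. By periodicity, for any odd $n$ we may write this as
\[\varphi\colon\Sym\Sigma^{-n}E\longrightarrow E\oplus\Sigma^{-n}E .\]

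\begin{lemma}\label{lem:conf}
An element $a\in O$ is $n$-negligible if and only if $G_n(\varphi)$ sends $\exp(a)$ to the base point.
\end{lemma}

\begin{proof}
The functor $\BAR^n$ is the tensor in $\cA$ with the pointed space $S^n$. Let $Y$ have weight $1$, and tensor $\Sym Y\to E\oplus Y$ with a finite pointed complex $T$. In weight $m$ we obtain the quotient map
\[(T^{\wedge m}\otimes Y^{\otimes m})_{h\Sigma_m}\longrightarrow\big((T^{\wedge m}/\text{fat diagonal})\otimes Y^{\otimes m}\big)_{h\Sigma_m}.\]
This standard formula holds for finite pointed sets by expanding the tensor products, and follows in general by geometric realization.

Take $T=S^n$ and $Y=\Sigma^{-n}E$. Atiyah duality identifies the map with $E_{h\Sigma_m}\to(E^{\Conf_m(\mathbb R^n)})_{h\Sigma_m}$. The norm turns this into the restriction $E^{B\Sigma_m}\to E^{B_m(\mathbb R^n)}$, and turns the weight $m$ part of $\exp(a)$ into $P_m(a)$.
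\end{proof}

\begin{proposition}\label{prop:reduction}
Suppose that $\Tor_q^{\Delta^i}(N,O)=0$ for all $q>0$ and all odd $i\geq1$. Then for odd $n\geq3$, the set of $n$-negligible elements is $v(\Delta^n_1)$.
\end{proposition}

\begin{proof}
Let $B=E\oplus\Sigma^{-n}E$, and let $B_\bullet=\Sym Y_\bullet\to B$ be its monadic resolution. Thus $Y_0=\Sigma^{-n}E$, and $Y_{q+1}$ is the augmentation ideal of $B_q$. By the extra degeneracy, $\pi_*B_\bullet\to\pi_*B$ is a weak equivalence of simplicial strictly graded commutative $E_*$-algebras. The source is cofibrant by Theorem~\ref{thm:recall}(1). The target is cofibrant because it is exterior on an odd class. So the map is also a weak equivalence on indecomposables.

Thus $Q^i(B_\bullet)$ is a complex of free $\Delta^i$-modules that is contractible for even $i$, and homotopy equivalent to the Koszul resolution of $O$ for odd $i\geq1$. These homotopy equivalences preserve weights, and the Koszul resolution is generated in weights at most $p^h$.

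Applying $O\otimes_{\Delta^i}-$, we see that the derived indecomposables $|Y_\bullet|$ of $B$ vanish in weights above $p^h$. Replace each $Y_q$ by its part of weight at most $p^h$. As algebra maps preserve weights, we still have a simplicial algebra. Its realization is still $B$, since derived indecomposables detect equivalences in $\cA$. The description of $Q^i(B_\bullet)$ still holds, since passing to the submodule generated in weights at most $p^h$ is an additive functor. Now each $Y_q$ has finite total rank, and \eqref{eq:N} gives
\begin{equation}\label{eq:rows}
H_q\big(G_i(B_\bullet)\big)=\begin{cases}\Tor_q^{\Delta^i}(N,O)&i\text{ odd},\\0&i\text{ even}.\end{cases}
\end{equation}

Let $X_q$ be the $q$-skeleton of the realization in $\cA$. The cofiber of $X_{q-1}\to X_q$ is $W_q=\BAR^q\Sym\bar Y_q$, where $\bar Y_q$ is the nondegenerate summand of $Y_q$. This summand lies in weights above $q$, so $X_q=B$ for large $q$. As usual, the composites $W_q\to\BAR X_{q-1}\to\BAR W_{q-1}$ induce the differentials $d$ of the normalized complexes in \eqref{eq:rows}.

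Suppose that $g\in G_n(X_0)$ first becomes trivial in $G_n(X_q)$, with $q\geq2$. Apply Lemma~\ref{lem:exact} to $W_q\to\BAR X_{q-1}\to\BAR X_q$. It shows that the image of $g$ in $G_n(X_{q-1})$ comes from some $z\in G_{n-1}(W_q)$. Since this image also comes from $X_{q-2}$, we have $dz=0$. By \eqref{eq:rows} and the hypothesis, $z=dz'$ for some $z'\in G_{n-2}(W_{q+1})$. Then $z$ comes from $G_{n-1}(X_q)$, so its image in $G_n(X_{q-1})$ is trivial. This is a contradiction.

So an element that becomes trivial in $G_n(B)$ already does so in $G_n(X_1)$. By Lemma~\ref{lem:exact}, these elements are exactly the boundaries in degree $0$. They form the kernel of $N\to N\otimes_{\Delta^n}O$, which is $v(\Delta^n_1)$ by the Koszul resolution. We conclude by Lemma~\ref{lem:conf}.
\end{proof}

\section{Isogeny complexes}\label{sec:isog}

We now verify the hypothesis of Proposition~\ref{prop:reduction} and prove Theorem~\ref{thm:negligible}.

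For a sequence $\bj=(j_1,\dots,j_q)$ of positive integers, the ring $A_{\bj}=A_{j_1}\otimes_O\dots\otimes_OA_{j_q}$ classifies chains of isogenies $\GG_0\to\dots\to\GG_q$ of degrees $p^{j_1},\dots,p^{j_q}$. Let $s,t\colon O\to A_{\bj}$ classify $\GG_0$ and $\GG_q$.

Via $s$, the scheme $\Spec A_{\bj}$ parametrizes flags of finite subgroups of $\GG$. Via $t$, it parametrizes flags of finite subgroups of the dual group $\GG^\vee$. Indeed, an isogeny onto a one-dimensional formal group over a perfect field is a power of Frobenius. So this second flag scheme, which is projective over $O$, has a one-point closed fiber and is therefore finite, and it has the same Artinian points as $\Spec A_{\bj}$. Thus $t$ is finite. It is flat because $A_{\bj}$ is Cohen--Macaulay, and both $s$ and $t$ are \'etale after inverting $p$.

For $A=A_{\bj}$ and $u\in\{s,t\}$, put
\[D_u(A)=\{y\in A[1/p]:\Tr_u(yA)\subset O\}\cong\Hom_u(A,O).\]
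Then $\Delta^1_{j_1}\otimes_O\dots\otimes_O\Delta^1_{j_q}=D_s(A_{\bj})$. We think of its elements as functions on chains of isogenies over geometric points of characteristic zero. In these terms, the product in $\Delta^1$ is given by summing over the factorizations of an isogeny. Let $W$ denote the Witt vectors of $\kappa$.

\begin{lemma}\label{lem:trace}
There are elements $w_j\in p^jW^\times\subset A_j$, multiplicative under composition of isogenies, such that $v(y)=\Tr_t(w_jy)$ for $y\in\Delta^1_j$. Moreover $D_s(A_1)=p^{-1}cA_1$. We have $v(\Delta_1^{2k+1})=v(\Delta_1^{2k+2})=J_k$ and $p\in J_0\subset\fm$.
\end{lemma}

\begin{proof}
The map $v$ is right $O$-linear, so it has the stated form for unique $w_j\in A_j[1/p]$. Equation \eqref{eq:v} says that $w(f'f)=w(f')w(f)$ for composable isogenies. For the first claim it therefore suffices to show that $w_1\in pW^\times$.

Choose a $p$-typical coordinate $\xi$ and let $\tilde A=O[[\xi]]/([p](\xi)/\xi)$. Then $A_1=\tilde A^{\FF_p^\times}$ is a regular local ring, and $\tilde A$ is obtained from it by adjoining a $(p-1)$st root $\xi$ of a unit multiple of $c$. From the expansion $[p](\xi)/\xi=p+v_1\xi^{p-1}+\cdots$, we see that $p$ vanishes to order one along $c=0$ in $\Spec A_1$.

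The Morava stabilizer group acts on $E$ by $\EE_\infty$-maps. It commutes with $s$, $t$ and $v$, so it fixes $w_1$. Its ring of invariants in $O$ is $W$ (\cite[Lemma 1.33]{BG}, after extending scalars). Hence the characteristic polynomial of $w_1$ has coefficients in $W[1/p]$, and $w_1$ generates a finite extension of $W[1/p]$. The integers of this extension lie in $A_1$ by normality. Since $p$ has a simple zero on $\Spec A_1$, the extension is unramified, and so it is trivial. Thus $w_1\in W[1/p]$.

For $\gamma\in\Delta^1_1$, the definition of $v$ reads
\[\exp(v(\gamma))=1+\gamma+(\text{terms of weight at least }2p)\quad\text{in }\textstyle\prod_mK_0\Sym^mE .\]
Weight $1$ shows that $v(\gamma)\in\fm$. Take $\gamma=\Tr_s$, which is the function $y=1$. Both $s$ and $t$ have degree $(p^h-1)/(p-1)$, which is prime to $p$. So $\gamma$ is nonzero in $K_0\Sym^pE$, and $v(\gamma)$ is an element of $pW$ with the same valuation as $w_1$. Weight $p$ shows that $P_p(v(\gamma))$ is nonzero modulo $\fm$. On the other hand, $P_p(p^2)$ is divisible by $p$: the module $E^0(B\Sigma_p)$ is a summand of $E^0(BC_p)$, where this class is $p^2+(p^{2p-1}-p)[C_p]$. Since $P_p$ is multiplicative, $p^2$ does not divide $v(\gamma)$. So $w_1\in pW^\times$.

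Finally, $[p]'(\xi)$ is a unit multiple of $p$, so $\tilde A$ has different $(p/\xi)$ over $O$. Its different over $A_1$ is $(\xi^{p-2})$. Hence the different of $s\colon O\to A_1$ is $(p/c)$, which gives the formula for $D_s(A_1)$. The identification with $J_k$ follows from Theorem~\ref{thm:recall}(3), and the previous paragraph shows that $p\in J_0\subset\fm$.
\end{proof}

The proof of the next lemma is a conical contraction in the sense of Quillen \cite{Qui}, carried out in families.

\begin{lemma}\label{lem:support}
For $k\geq0$, the right $O$-modules $\Tor_q^{\Delta^{2k+1}}(N,O)$ are supported at $\fm$.
\end{lemma}

\begin{proof}
These groups are computed by the normalized bar complex. Its degree $q$ term is the sum of the modules $c_j^kD_s(A_{\bj})$ over sequences $\bj$ of length $q$, where $j=j_1+\dots+j_q$. Multiply each summand by $w_j$. By Lemma~\ref{lem:trace}, every face map then becomes summation along the fibers of the map that forgets one of $\GG_0,\dots,\GG_{q-1}$.

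View chains of isogenies as flags $H_0\supsetneq\dots\supsetneq H_{q-1}\neq0$ in $\GG^\vee$. At a geometric point of $\Spec O[1/p]$, our complex is now the augmented chain complex of the poset of nonzero finite subgroups of $\GG^\vee$. Integrally, it is the subcomplex given by the lattices $p^jc_j^kD_s(A_{\bj})$.

We first rewrite these lattices in terms of $t$. Both $D_s(A_j)$ and $D_t(A_j)$ are canonical modules of the Cohen--Macaulay local ring $A_j$, so they are isomorphic. Thus
\[p^jD_s(A_j)=e_jD_t(A_j)\]
for some $e_j\in A_j[1/p]^\times$. For either $u$, an element $y$ lies in $D_u(A_{\bj})$ exactly when the trace of $yA_{\bj}$ to $A_j[1/p]$ lies in $D_u(A_j)$. So we also have $p^jD_s(A_{\bj})=e_jD_t(A_{\bj})$. This equation determines the image of $e_j$ up to a unit of $A_{\bj}$. Since $D_u(A_{\bj})$ is the tensor product of the $D_u(A_{j_r})$, it follows that the $e_j$ are multiplicative under composition, up to units.

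Put $\epsilon_j=e_jc_j^k$. Our lattice is $\epsilon_jD_t(A_{\bj})$, which is the dual under $\Tr_t$ of the fractional ideal $\epsilon_j^{-1}A_{\bj}$. This ideal is pulled back from the scheme parametrizing $H_0$.

We claim that $\epsilon_1$ is a unit on the open subscheme of $\Spec A_1$ where the isogeny is \'etale. This is the locus where $c$ is invertible. The corresponding subgroup of $\GG^\vee$ is of multiplicative type there, and so is rigid. Hence $t$ is \'etale on this locus, and $D_t(A_1)$ restricts to the structure sheaf. Lemma~\ref{lem:trace} gives $e_1D_t(A_1)=cA_1$, and the claim follows.

Now let $S$ be the strict henselization of $O$ at a prime other than $\fm$, and base change along $O\to S$ using $t$. The group $\GG[p]$ has a nonzero \'etale quotient over $S$, so $\GG^\vee_S$ contains a subgroup $\mu\cong\mu_p$. Let $H\subset\GG^\vee$ be a finite locally free subgroup over an $S$-scheme. Locally on the base, the map $\mu\to\GG^\vee/H$ is either zero or a closed immersion, because $\mu$ is of multiplicative type. So $H+\mu$ is a finite locally free subgroup, compatibly with base change. Locally, its isogeny either equals that of $H$ or differs from it by an \'etale isogeny of degree $p$. By the claim, $\epsilon(H+\mu)$ is a unit multiple of $\epsilon(H)$.

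The inclusions $H\subset H+\mu\supset\mu$ give a contraction of the augmented chain complex of our poset. It sends a flag with largest term $H_0$ to a signed sum of flags with largest term $H_0+\mu$, where $H_0=0$ for the empty flag and degenerate flags are discarded. Each term is the pushforward along a map between open and closed subschemes of the flag schemes over $S$. These maps identify the fractional ideals generated by $\epsilon^{-1}$, so the pushforwards preserve the dual lattices. The bar complex is therefore contractible after base change to $S$. As $S$ is faithfully flat over the localization of $O$ at the chosen prime, the lemma follows.
\end{proof}

We recall the acyclicity lemma of Peskine and Szpiro \cite[Lemme 1.8]{PS}. Let $0\to L_r\to\dots\to L_0$ be a complex of finitely generated modules over a noetherian local ring. If $\operatorname{depth}L_q\geq q$ for all $q$ and the homology has finite length, then $H_q=0$ for $q>0$.

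\begin{proof}[Proof of Theorem~\ref{thm:negligible}]
Let $\cC(k)$ be the Koszul complex computing $\Tor^{\Delta^{2k+1}}(N,O)$. It is the subcomplex of the bar complex with terms $c_j^kC_j$ for $0\leq j\leq h$, and its differential is right $O$-linear. The $A_j$-module $C_j$ is free over $O$ via $s$. It therefore has depth $h$, and so it is also free via $t$. By Lemma~\ref{lem:support} and the acyclicity lemma, $\cC(k)$ is exact in positive degrees. Proposition~\ref{prop:reduction} and Lemma~\ref{lem:trace} now give the first statement. We also have $H_0(\cC(k))=O/J_k$.

For the second statement, consider a geometric point of $\Spec A_j[1/p]$, and let $H$ be the kernel of its isogeny. The fiber of $C_j$ at this point is a reduced homology group of the poset of proper nonzero subgroups $L$ of $H$. If $pH\neq0$, this poset is contractible, by $L\subset L+pH\supset pH$. Since $C_j$ is $p$-torsion free, it is thus a module over the quotient of $A_j$ on which $p$ kills the kernel of the isogeny. Over this quotient, $[p]$ factors through the isogeny. Taking derivatives gives $p=c_jc_j'$ for some $c_j'$. The element $c_h'$ is a unit, because $[p]$ has degree $p^h$.

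Hence $p\,\cC(k-1)\subset\cC(k)$ for $k\geq1$. The quotient complex has terms isomorphic to $C_j/c_j'C_j$. They vanish for $j\geq h$. They have depth at least $h-1$, since $c_j'$ divides $p$ and so acts injectively on $C_j$. The homology of the quotient has finite length, so its $H_1$ vanishes by the acyclicity lemma. We conclude that multiplication by $p$ is an injection
\[O/J_{k-1}\hookrightarrow O/J_k .\]
By Lemma~\ref{lem:trace}, the element $1$ has order $p$ in $O/J_0$. So $p^k$ has order $p$ in $O/J_k$.
\end{proof}

\section{Torsion in $\EE_n$-rings}

It remains to relate Theorem~\ref{thm:negligible} to the existence of algebras.

\begin{lemma}\label{lem:obstruction}
Let $n\geq1$, and let $R$ be an $\EE_n$-$E$-algebra with $K_*R\neq0$. If $a\in O$ vanishes in $\pi_0R$, then $a$ is $(n+1)$-negligible.
\end{lemma}

\begin{proof}
Since $R\neq0$, we have $a\in\fm$. Let $M$ be the Thom spectrum of the $n$-fold loop map $\Omega^nS^{n+1}\to BGL_1E$ determined by the unit $1+a$. By \cite{ACB}, $M$ is the versal $\EE_n$-$E$-algebra with $a=0$, so there is an algebra map $M\to R$.

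The space $\Omega^nS^{n+1}$ is the classifying space of the monoid $\coprod_mB_m(\mathbb R^{n+1})$. So $M=E\otimes_FE$, where $F$ is the free $\EE_{n+1}$-$E$-algebra on a class $x$ of degree $0$, and the two $\EE_{n+1}$-maps $F\to E$ send $x$ to $1+a$ and to $1$. After replacing the generator $x$ by $x-1$, they send it to $a$ and to $0$. The two maps become homotopic in $M$, and hence in $R$. Since $\kappa\to K_*R$ is injective, they agree on $K_*F$. On the summand $E\otimes\Sigma^\infty_+B_m(\mathbb R^{n+1})$ with $m\geq1$, the first map is $P_m(a)$ and the second is zero.
\end{proof}

\begin{lemma}\label{lem:construction}
Let $n\geq1$ and $a\in J_{\lfloor n/2\rfloor}$. There is an $\EE_n$-$E$-algebra $R$ with $K_*R\neq0$ in which $a=0$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:trace}, $a=v(\gamma)$ for some $\gamma\in\Delta^{n+1}_1$. Let $\Lambda=\bigoplus_m\Sym^mE$, with generator $x$. For $b\in O$, let $\chi_b\colon\Lambda\to E$ be the $\EE_\infty$-map sending $x$ to $b$.

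The element $\gamma$ classifies a map between free algebras on classes of degree $-n-1$ and weights $p$ and $1$. Its $(n+1)$-fold bar construction is a map of $\EE_{n+1}$-coalgebras. Dualizing as in the proof of Lemma~\ref{lem:free}, we obtain a map of $\EE_{n+1}$-$E$-algebras $\gamma^*\colon\Lambda\to\Lambda$. It kills $x$, because the weights in its target are multiples of $p$. Put $\chi'=\chi_1\circ\gamma^*$. The equation $a=v(\gamma)$ says that $\chi'$ and $\chi_a$ agree on $\pi_0\Lambda$ modulo $\fm$.

Regard $E$ as an $\EE_\infty$-$\Lambda$-algebra through $\chi_a$, and let $R$ be its base change along $\chi'$. Base change along an $\EE_{n+1}$-map is $\EE_n$-monoidal, so $R$ is an $\EE_n$-$E$-algebra. In $\pi_0R$ we have $a=\chi_a(x)=\chi'(x)=0$.

Choose polynomial generators $z_1,z_2,\dots$ of $\pi_0\Lambda$ with $\chi_a(z_i)=0$. Through $\chi_a$, the $\Lambda$-module $E$ is the colimit of the Koszul complexes $\Lambda/z_1\otimes_\Lambda\dots\otimes_\Lambda\Lambda/z_r$. Hence $R$ is the colimit of the $E$-modules $E/\chi'(z_1)\otimes_E\dots\otimes_EE/\chi'(z_r)$. Every $\chi'(z_i)$ lies in $\fm$, so the transition maps are injective on $K_*$. Thus $K_*R\neq0$.
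\end{proof}

We can now deduce the results of the introduction.

\begin{proof}[Proof of Theorem~\ref{thm:Ealg}]
An $E$-module $R$ has nonzero $K(h)$-localization exactly when $K_*R\neq0$. Existence follows by localizing the algebra of Lemma~\ref{lem:construction}. Conversely, an $\EE_n$-algebra is an $\EE_{2k}$-algebra for $k=\lfloor n/2\rfloor$. So Lemma~\ref{lem:obstruction} and Theorem~\ref{thm:negligible} give $a\in J_k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:negligible}, $p^k$ lies in $J_{k-1}$ but not in $J_k$. The first fact and Lemma~\ref{lem:construction} give a nonzero $K(h)$-local $\EE_{2k-1}$-ring with $p^k=0$. If $R$ is any $\EE_{2k}$-ring with $p^k=0$, the second fact and Theorem~\ref{thm:Ealg} give $L_{K(h)}(E\otimes R)=0$. So $R$ is $K(h)$-acyclic.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:may}]
We argue as in \cite{MNN,Hahn}. Let $R$ be an $\EE_{2k}$-ring, and let $x\in\pi_*R$ be killed by $p^k$ and have nilpotent image in $H_*(R;\FF_p)$. Inverting $x$ is an $\EE_{2k-1}$-monoidal localization of left $R$-modules. The telescope $R[x^{-1}]$ is the endomorphism ring of the localized unit, so it is an $\EE_{2k}$-ring.

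In this ring $p^k=0$. It is therefore rationally trivial, and it is $K(h)$-acyclic for $0<h<\infty$ by Theorem~\ref{thm:main}. It is $\FF_p$-acyclic by assumption. A $p$-local ring spectrum with these properties is zero, by the nilpotence theorem \cite[Theorem 3]{HS}. So $x$ is nilpotent.

If $n<2k$, take a nonzero $K(1)$-local $\EE_n$-ring with $p^k=0$. Its mod $p$ homology vanishes, so the criterion fails for $x=1$.
\end{proof}

\end{document}
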